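\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\FF{\mathbb F}
\newcommand\V{\mathcal V}
\newcommand\Fix{\mathrm{Fix}}

\title{Free limits of groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $k$-generator group of $C^2$ diffeomorphisms of the interval either is solvable or has markings which converge to the free group of rank $m$, for every $m\geq k+4$. Thus these groups satisfy the Girth Alternative, although they do not satisfy the Tits alternative. As part of the proof, we show that a group of $C^2$ diffeomorphisms of the interval or the circle which satisfies a law is solvable. Both statements fail in class $C^1$: we construct a $2$-generator group of $C^1$ diffeomorphisms of the interval which satisfies a law and is not virtually solvable.
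\end{abstract}

\maketitle

\section{Introduction}

The Tits alternative says that a finitely generated linear group is virtually solvable or contains a nonabelian free group. For diffeomorphisms of the interval this is false, even in class $C^\infty$. Thompson's group $F$ is not virtually solvable and has no nonabelian free subgroup \cite{BS}, yet it acts faithfully by $C^\infty$ diffeomorphisms \cite{GS}.

Akhmedov, Stein and Taback \cite{AST} showed that the missing free groups reappear as limits. A \emph{marking} of length $m$ of a group $G$ is an ordered generating $m$-tuple, and its \emph{girth} is the length of its shortest relation. We say that $G$ \emph{converges to the free group} $\FF_m$ if it has markings of length $m$ with arbitrarily large girth. This is convergence in the space $\mathcal G_m$ of marked groups, in which Sela's limit groups are the limits of free groups \cite{CG}. It is proved in \cite{AST} that $F$ converges to $\FF_m$ for $m\geq3$, and Brin \cite{B} added the case $m=2$.

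This suggests a substitute for the Tits alternative. In Akhmedov's terminology, a class of finitely generated groups satisfies the \emph{Girth Alternative} if each member is virtually solvable or has markings of arbitrarily large girth. He established it for linear, hyperbolic and one-relator groups \cite{Ak1}, and for groups of piecewise linear homeomorphisms of the interval \cite{Ak2}. The latter paper raises the question of going beyond the piecewise linear setting, and treats groups which have sufficiently many hyperbolic-like elements. A related question, discussed by Navas \cite{N3}, is whether a group acting on the interval and satisfying a law must be virtually solvable. A group with a law has no free limit. The converse fails for abstract groups: Olshanskii and Sapir \cite{OS} exhibit a group of bounded girth which contains a nonabelian free subgroup.

The goal of this paper is to settle both questions for diffeomorphisms of class $C^2$ and of class $C^1$. Our main result, Theorem \ref{thm:main}, is that \emph{every $k$-generator group of orientation-preserving $C^2$ diffeomorphisms of $[0,1]$ is either solvable or converges to $\FF_m$ for all $m\geq k+4$}. No assumption is made on the dynamics. Solvable groups of such diffeomorphisms have been described by Navas \cite{N1}, so the exceptions are understood. In Theorem \ref{thm:law} we show that a group of $C^2$ diffeomorphisms with a law of length $\ell$ is solvable of derived length less than $2^{\ell+1}$, whether or not it is finitely generated. Corollary \ref{cor:circle} treats the circle.

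In Section \ref{sec:homeo} we show by a ping-pong argument that a group without free limits contains an element which dominates all the others near an endpoint. In Section \ref{sec:C2} we conjugate by high powers of such an element. The generators then tend to translations and the commutators tend to the identity, so that far apart copies of a subgroup become independent. This turns bounded girth into a law for a subgroup, and a law into a shorter law. The remaining case is that of a group which is not discrete near a hyperbolic fixed point. There we show that the group is affine or locally approximates $\mathrm{PSL}_2(\R)$.

Several of these ideas have earlier sources. Padding generators with long powers is used in \cite{Ak1,AST,OS}, and the idea of working near an endpoint, where the generators simplify, comes from \cite{AST}. Lemma \ref{lemma:separate} is a dynamical form of a familiar trick with wreath products; compare \cite{BE}. Producing local flows at a hyperbolic fixed point is a method of Nakai \cite{Nk} and Rebelo \cite{R}.

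In Section \ref{sec:C1} we show that some regularity is necessary. Theorem \ref{thm:C1} gives a $2$-generator group of $C^1$ diffeomorphisms of the interval which satisfies a law and is not virtually solvable. So the Girth Alternative fails for $C^1$ diffeomorphisms, and hence for homeomorphisms.

We do not decide the classes $C^{1+\alpha}$ with $0<\alpha<1$, and we do not treat piecewise smooth maps. The bound $k+4$ is not claimed to be optimal; for $F$ itself the ranks in \cite{AST,B} are better.

\section{Preliminaries}

\subsection{Diffeomorphisms of the interval}

All homeomorphisms preserve orientation, and they are composed from right to left. We write $T_s$ for the translation $u\mapsto u+s$ of $\R$, and $G'$ and $G^{(j)}$ for the terms of the derived series of $G$. The \emph{orbitals} of a group $A$ acting on an interval are the components of the complement of its fixed set $\Fix(A)$.

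Let $c$ be an endpoint of an interval on which $G$ acts. An element $t\in G$ is \emph{dominant at $c$} if its other fixed points do not accumulate at $c$, and for every $g\in G$ there is $N\in\Z$ with $t^{-N}\leq g\leq t^N$ near $c$.

The $C^2$ hypothesis enters through two classical results; see \cite[Sections 4.1 and 3.6]{N2}.

\begin{fact}[Szekeres]\label{fact:szekeres}
A $C^2$ diffeomorphism of $[c,d)$ without fixed points in $(c,d)$ is the time-one map of a $C^1$ vector field on $[c,d)$ which vanishes only at $c$.
\end{fact}

\begin{fact}[Sternberg]\label{fact:sternberg}
Suppose that a $C^2$ diffeomorphism $t$ fixes an interior point $p$, and that $\kappa=Dt(p)<1$. Then there is a $C^1$ coordinate which identifies the basin of attraction of $p$ with $\R$ and $t$ with $x\mapsto\kappa x$.
\end{fact}

The first of these has the following standard consequence.

\begin{lemma}\label{lemma:zoom}
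Let $t$ be a $C^2$ diffeomorphism of $[c,d]$ with $t(x)>x$ on $(c,d)$. Let $\mathcal D$ be the group of germs at $c$ of $C^1$ diffeomorphisms $g$ such that $t^{-N}\leq g\leq t^N$ near $c$ for some $N$. There is a $C^1$ coordinate, identifying $(c,d)$ with $\R$ and $t$ with $T_1$, in which the following hold.
\begin{enumerate}
\item If $g\in\mathcal D$, every sequence of integers $j\to+\infty$ has a subsequence along which $t^jgt^{-j}$ converges to a translation.
\item If $g\in\mathcal D'$, then $t^jgt^{-j}$ converges to the identity as $j\to+\infty$.
\end{enumerate}
The convergence is in the $C^1$ topology on compact sets.
\end{lemma}

\begin{proof}
Let $X$ be the vector field of Fact \ref{fact:szekeres}, let $t^s$ be its flow, and use the time of this flow as a coordinate. Write $g(x)=t^{s(x)}(x)$, where $|s(x)|\leq N$ near $c$. The derivatives with respect to $s$ of $\log X(t^sx)$ and of $\log(t^sx-c)$ both tend to $DX(c)$ as $x\to c$, uniformly for $|s|\leq N$. Therefore
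$$\lim_{x\to c}\frac{X(g(x))}{X(x)}=\lim_{x\to c}\frac{g(x)-c}{x-c}=Dg(c).$$
The derivative of $g$ in the new coordinate is $Dg(x)X(x)/X(g(x))$, so it tends to $1$ at $-\infty$. Since $g$ has bounded displacement there, (1) follows. Translations commute, so (1) implies (2).
\end{proof}

There is a symmetric statement at $d$, with $j\to-\infty$ and possibly a different coordinate. Convergence to the identity does not depend on the coordinate. Hence, if $L$ is a group of diffeomorphisms of $[c,d]$ in which $t$ is dominant at both ends, then in the coordinate of Lemma \ref{lemma:zoom} every $g\in L'$ satisfies
\begin{equation}\label{eq:decay}
g(u)-u\longrightarrow0\qquad\text{as }u\to\pm\infty.
\end{equation}

\subsection{Girth and identities with constants}

We allow markings to contain repeated or trivial elements; this cannot happen once the girth exceeds $2$. A \emph{law} of $G$ is a nontrivial reduced word which vanishes on all tuples of elements of $G$. Every law implies a law in two variables, since $\FF_2$ contains free groups of every finite rank. Bounded girth gives something weaker than a law.

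\begin{definition}
An \emph{alternating word} with $n$ constants is a word
$$W(x,y;z_1,\dots,z_n)=p_r\,c_{r-1}\,p_{r-1}\cdots c_1\,p_1,\qquad r\geq1,$$
in which the syllables $p_j$ are alternately nonzero powers of $x$ and of $y$, and each $c_j$ is $1$ or some $z_i^{\pm1}$. Its \emph{content} is the nontrivial word $W_0=p_r\cdots p_1$. A group $G$ \emph{satisfies} $W$ if it has a marking of length $n$, and $W(f,g;S)=1$ for all $f,g\in G$ and all markings $S$ of length $n$.
\end{definition}

A $k$-generator group with a law satisfies an alternating word with $n$ constants for every $n\geq k$: take a law in two variables, in which no constant occurs.

\begin{lemma}\label{lemma:alternating}
Suppose that $G$ has a marking of length $n$ and does not converge to $\FF_{n+2}$. Then $G$ satisfies an alternating word with $n$ constants.
\end{lemma}

\begin{proof}
There are finitely many nontrivial elements of $\FF_{n+2}$ such that every marking of length $n+2$ satisfies one of them. Their normal closures have nontrivial intersection. So, as in \cite{OS}, there is a single nontrivial reduced word $w(x,y,X_1,\dots,X_n)$ which vanishes on all these markings. Let $\ell$ be its length, and obtain $W$ by substituting
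$$X_i=x^{i\ell}z_i\,y^{i\ell}$$
and reducing. If $(s_i)$ is a marking, then so is $(f,g,(f^{i\ell}s_ig^{i\ell}))$. Hence $W(f,g;(s_i))=1$.

It remains to see that $W$ is alternating. Before reduction, the subword between two consecutive constants has the form $a^pvb^q$, where $a,b\in\{x,y\}$, the exponents $p,q$ are nonzero multiples of $\ell$, and $v$ is a reduced word in $x,y$ of length less than $\ell$. Its reduced form begins with a nonzero power of $a$ and ends with a nonzero power of $b$, unless $a=b$, $p=-q$ and $v=1$. That exception would mean that $w$ contains $X_iX_i^{-1}$ or $X_i^{-1}X_i$. The powers preceding the first constant and following the last one survive for the same reason. So every constant in $W$ has a power of $x$ on one side and a power of $y$ on the other.
\end{proof}

\section{Free limits of groups of homeomorphisms}\label{sec:homeo}

In this section $G$ acts on $(0,1)$ by homeomorphisms, not necessarily faithfully. We first need to displace several intervals with one element.

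\begin{lemma}\label{lemma:displace}
Let $C_1,\dots,C_e$ be compact intervals, each contained in an orbital of a group $A$. Then there is $f\in A$ with $f(C_i)\cap C_i=\emptyset$ for all $i$.
\end{lemma}

\begin{proof}
Write $C_e=[\alpha,\beta]$ and choose $h\in A$ with $h(\alpha)>\beta$. If $e=1$, take $f=h$. Otherwise choose by induction $g\in A$ which displaces, for each $i<e$, the smallest interval containing $h^{-1}(C_i)\cup C_i\cup h(C_i)$. Both $g$ and $hgh$ displace $C_1,\dots,C_{e-1}$. If $g$ does not displace $C_e$, then $g(\beta)\geq\alpha$, and so $hgh(\alpha)>hg(\beta)\geq h(\alpha)>\beta$.
\end{proof}

A compact set $C$ disjoint from $\Fix(A)$ meets only finitely many orbitals. Applying the lemma to one interval in each of them, we obtain $f\in A$ for which the sets $f^j(C)$, $j\in\Z$, are pairwise disjoint and converge to a finite set as $j\to+\infty$.

\begin{proposition}\label{prop:common}
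Suppose that $G$ satisfies an alternating word. If $A,B\leq G$ and both $\Fix(A)$ and $\Fix(B)$ accumulate at $0$, then so does $\Fix(A)\cap\Fix(B)$.
\end{proposition}

\begin{proof}
Let the word $W$ have $r$ syllables and $n$ constants. Fix a marking $S$ of length $n$, and put $\Sigma=\{1\}\cup S\cup S^{-1}$. Suppose that $\Fix(A)\cap\Fix(B)$ misses $(0,\delta)$. Choose points
$$\delta>q_0>q_1>\dots>q_{4r+3}$$
of $\Fix(B)$, each so much smaller than its predecessor that $(q_{i+1},q_i)$ meets $\Fix(A)$ and $s(q_{i+1})<q_i$ for all $s\in\Sigma$. Call the intervals $[q_{i+1},q_i]$ \emph{cells}, and let $K$ be their union.

We first put two conjugates of $A$ in general position with respect to $\Sigma$. The compact set $Z=\Fix(A)\cap K$ misses $\Fix(B)$. So there is $h\in B$ such that the sets $h^j(Z)$ are pairwise disjoint and converge to a finite set $Y$. Choose $j_1$ so that $Z_1=h^{j_1}(Z)$ misses the finite set $\Sigma Y$. Then choose $j_2$ so large that $Z_2=h^{j_2}(Z)$ satisfies $\Sigma Z_2\cap Z_1=\emptyset$. Put $A_i=h^{j_i}Ah^{-j_i}$. As $h$ preserves each cell, $Z_i=\Fix(A_i)\cap K$, and this set meets every cell.

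Take open neighborhoods $U_i$ of $Z_i$ with $\Sigma U_1\cap U_2=\emptyset$; then also $\Sigma U_2\cap U_1=\emptyset$. Choose $f_i\in A_i$ whose nonzero powers all move $K\setminus U_i$ off itself. The middle cell is connected, so it contains a point $\xi\notin U_1\cup U_2$.

Apply the $2r-1$ factors of $W(f_1,f_2;S)$ to $\xi$ in turn. Each moves a point of a cell at most into a neighboring cell, so the trajectory stays in $K$. A nonzero power of $f_i$ therefore takes the current point from outside $U_i$ into $U_i$, and the next constant leaves it outside $U_{3-i}$. The trajectory ends in $U_1\cup U_2$. Thus $W(f_1,f_2;S)$ moves $\xi$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:dominant}
Suppose that $G$ satisfies an alternating word, and let $H$ be the set of elements whose fixed points accumulate at $0$.
\begin{enumerate}
\item $H$ is a normal subgroup, and any finitely many of its elements have common fixed points accumulating at $0$.
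\item $G/H$ has a bi-invariant total order in which $gH$ is positive exactly when $g(x)>x$ near $0$.
\item If $G$ has no fixed point in $(0,1)$, it contains an element dominant at $0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Statement (1) follows from Proposition \ref{prop:common} by induction. If $g\notin H$, then $g(x)-x$ has a constant sign near $0$. For $h\in H$, the element $gh\notin H$ has the same sign, because it agrees with $g$ on $\Fix(h)$. Products and conjugates of positive elements are positive, which gives (2).

In (3) we have $H\neq G$, by (1) and finite generation. Among the members of a finite symmetric generating set, let $t$ have the largest image in $G/H$. Then $t$ is positive, and $t^{-2}<s<t^2$ near $0$ for every generator $s$. Hence $t$ is dominant at $0$.
\end{proof}

\section{Free limits of groups of $C^2$ diffeomorphisms}\label{sec:C2}

Until Theorem \ref{thm:law}, we assume that $G=\langle s_1,\dots,s_k\rangle$ satisfies an alternating word $W$ with $n\geq k+2$ constants, and that $G$ acts on $[0,1]$ by $C^2$ diffeomorphisms with no fixed point in $(0,1)$. The action need not be faithful. We denote the stabilizer of $p$ by $G_p$.

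\begin{definition}
An element $\tau\in G$ is \emph{adapted to $0$} if it is dominant at $0$, satisfies $\tau(x)>x$ near $0$, and its smallest positive fixed point $p$ is of one of the following two kinds:
\begin{enumerate}
\item $p=1$, and $\tau$ is dominant at $1$;
\item $p<1$, and $D\tau(p)<1$.
\end{enumerate}
Elements adapted to $1$ are defined symmetrically.
\end{definition}

In both cases $\tau$ is dominant at each end of $[0,p]$ for the action of $G_p$. In the second case this follows by comparing derivatives at $p$.

\begin{lemma}\label{lemma:adapted}
Either $G$ contains an adapted element of the first kind, or each endpoint has an adapted element of the second kind.
\end{lemma}

\begin{proof}
By Corollary \ref{cor:dominant}, each endpoint has a dominant element. Suppose that no element dominant at $0$ has an interior fixed point, and let $t$ be such an element with $t(x)>x$. For $g\in G$ and large $N$ we have $t^Ng^{\pm1}\geq t$ near $0$. These two elements are then dominant at $0$, so they move every interior point to the right. This gives $t^{-N}\leq g\leq t^N$ on $[0,1]$, and $t$ is of the first kind. The same reasoning applies at $1$.

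We may therefore assume that each endpoint has a dominant element with an interior fixed point. By symmetry it suffices to consider $0$. Let $t$ be dominant at $0$, with $t(x)>x$ on $(0,b)$ and $t(b)=b<1$. Choose $h\in G$ with $q=h(b)<b$. There are $N_0$ and $\epsilon\in(0,q)$ such that $ht^{N_0}\geq t$ on $(0,\epsilon]$. For $N\geq N_0$, the element $\tau=ht^N$ is then dominant at $0$ and has no fixed point in $(0,\epsilon]$.

As $N\to\infty$, the map $\tau$ tends uniformly on $[\epsilon,b]$ to the constant $q$. So its first positive fixed point $p$ tends to $q$. Let $X$ be the vector field which Fact \ref{fact:szekeres} provides for $t$ on $(0,b]$. Then $Dt^N(x)=X(t^Nx)/X(x)$ tends to $0$ uniformly near $q$. Hence $D\tau(p)<1$ for large $N$.
\end{proof}

The next lemma removes the constants from an identity when they are long translations. Let $V(x_1,\dots,x_e;z_1,\dots,z_\nu)$ be a word. Form a new word $\widehat V$ as follows. Replace each letter $x_i^{\pm1}$ by a new variable $x_{i,\lambda}^{\pm1}$, where $\lambda\in\Z^\nu$ lists the exponent sums of $z_1,\dots,z_\nu$ to the left of that letter, and then delete all the $z_j$.

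\begin{lemma}\label{lemma:separate}
Let $P\leq L$ be groups of homeomorphisms of $\R$, and suppose that every element of $P$ satisfies \eqref{eq:decay}. Let $\theta$ range over a sequence in $\R^\nu$ along which $|\lambda\cdot\theta|\to\infty$ for every nonzero $\lambda\in\Z^\nu$. Suppose that for each $\theta$ in the sequence the translations $T_{\theta_j}$ lie in $L$, and
$$V(f_1,\dots,f_e;T_{\theta_1},\dots,T_{\theta_\nu})=1\qquad\text{for all }f_1,\dots,f_e\in L.$$
Then $\widehat V$ vanishes identically on $P$.
\end{lemma}

\begin{proof}
Taking all $f_i=1$ shows that each $z_j$ has exponent sum zero in $V$. So the displayed equation says that $\widehat V$ vanishes at $x_{i,\lambda}=T_{\lambda\cdot\theta}f_iT_{-\lambda\cdot\theta}$. Given arbitrary $f_{i,\mu}\in P$, put
$$f_i=\prod_\mu T_{-\mu\cdot\theta}\,f_{i,\mu}\,T_{\mu\cdot\theta},$$
where $\mu$ runs, in a fixed order, over the finitely many vectors occurring in $\widehat V$. After conjugation by $T_{\lambda\cdot\theta}$, the factor with $\mu=\lambda$ becomes $f_{i,\lambda}$. By \eqref{eq:decay}, every other factor tends to the identity uniformly on compact sets. Passing to the limit, $\widehat V$ vanishes at $(f_{i,\lambda})$.
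\end{proof}

\begin{proposition}\label{prop:law}
Let $\tau$ be adapted to $0$, with first fixed point $p$, and let $P$ be the group of restrictions to $[0,p]$ of elements of $(G_p)'$.
\begin{enumerate}
\item $P$ satisfies the law $W_0$.
\item If $G$ satisfies a law of length $\ell$, then $P$ satisfies a law of length less than $\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $(0,p)$ with $\R$ and $\tau$ with $T_1$ by Lemma \ref{lemma:zoom}. The elements of $P$ satisfy \eqref{eq:decay}.

(1) Choose a sequence of integers $j\to\infty$ along which $\tau^js_i\tau^{-j}$ converges to a translation for every $i$. Let $L$ be the group of homeomorphisms of $(0,p)$ which are limits, uniformly on compact subsets of $(0,p)$, of sequences in $G$. It contains $P$. For $N\geq1$ consider the $n$-tuple
$$S_N=\big(s_1\tau^{N},\ s_2\tau^{N^2},\ \dots,\ s_k\tau^{N^k},\ \tau^{N^{k+1}+1},\ \tau^{N^{k+2}},\ \dots,\ \tau^{N^n}\big).$$
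It is a marking, because $N^{k+1}+1$ and $N^{k+2}$ are coprime. The markings $\tau^jS_N\tau^{-j}$ converge to a tuple of translations $T_{\theta_i}\in L$, where $\theta_i-N^i$ does not depend on $N$. The identity $W=1$ passes to the limit, so
$$W(f,g;T_{\theta_1},\dots,T_{\theta_n})=1\qquad\text{for all }f,g\in L.$$
As $N\to\infty$, we have $|\lambda\cdot\theta|\to\infty$ for every nonzero $\lambda\in\Z^n$. By Lemma \ref{lemma:separate}, $\widehat W$ vanishes on $P$. Identifying all the variables that come from $x$, and all those that come from $y$, turns $\widehat W$ into $W_0$.

(2) Let $V$ be the law, and regard one variable $z$ occurring in it as a constant. Apply Lemma \ref{lemma:separate} with $L$ the restriction of $G_p$, with $\nu=1$, and with $\theta=1,2,3,\dots$. It shows that $\widehat V$ vanishes on $P$. This word is shorter than $V$. It is nonempty, because $\tau$ has infinite order and so $V$ is not a power of $z$. It is reduced, because two letters of $V$ separated by a nonzero power of $z$ become different variables.
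\end{proof}

Say that $G$ is \emph{discrete at $p$} if, whenever a sequence $g_j\in G$ tends to the identity in the $C^1$ topology on a neighborhood of $p$, we have $g_j(p)=p$ for all large $j$. We now deal with the case in which this fails.

\begin{proposition}\label{prop:flows}
Let $\tau$ be adapted to $0$ and of the second kind, with first fixed point $p$. If $G$ is not discrete at $p$, then $G^{(2)}$ acts trivially on $[0,1]$.
\end{proposition}

\begin{proof}
The basin $\Omega$ of $p$ is an open interval containing $(0,p]$. Use Fact \ref{fact:sternberg} to identify $\Omega$ with $\R$, preserving orientation, so that $p$ is the origin and $\tau(x)=\kappa x$. The left endpoint of $[0,1]$ becomes $-\infty$. We work in this coordinate. Call a map on an interval of $\R$ \emph{approximable} if it is a limit of elements of $G$, uniformly on compact subsets of that interval. Limits and compositions of approximable maps are approximable.

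\smallskip
\emph{Step 1: all translations are approximable.}
Let $g_j$ tend to the identity in the $C^1$ topology near the origin, with $g_j(0)\neq0$. Given $\rho>0$, choose integers $m_j\to\infty$ with $\kappa\rho\leq\kappa^{-m_j}|g_j(0)|\leq\rho$. The map $\tau^{-m_j}g_j\tau^{m_j}$ has derivative $Dg_j(\kappa^{m_j}x)$, which tends to $1$ uniformly on compact sets. So a subsequence converges to some $T_s$ with $\kappa\rho\leq|s|\leq\rho$. The approximable translations thus form a closed subgroup of $\R$ which is not discrete.

\smallskip
\emph{Step 2: vector fields.}
For an open interval $U$, let $\V(U)$ be the set of continuous functions $v\colon U\to\R$ with the following property. For every compact $C\subset U$, every $\eta>0$ and all sufficiently small $|\epsilon|$, there is $g\in G$ with
$$|g(x)-x-\epsilon v(x)|\leq\eta|\epsilon|\qquad\text{for }x\in C.$$
Composing group elements shows that $\V(U)$ is a vector space. It is closed under locally uniform limits, and by Step 1 it contains the constants. Conjugating shows that if $h$ is a translation or an element of $G$, with $h(U_1)\subset U$ and $v\in\V(U)$, then the pull-back $(v\circ h)/Dh$ lies in $\V(U_1)$. Finally, if $v\in\V(\R)$ is smooth, then its flow maps are approximable wherever they are defined, by the convergence of Euler's method.

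We claim the following, for $e=1,2$. \emph{If $\V(\R)$ contains the polynomials of degree less than $e$, and some $v\in\V(U)$ is not such a polynomial, then $x^e\in\V(\R)$.}

To see this, convolve $v$ with a smooth bump function of small support. The result is a limit of linear combinations of translates of $v$, so it lies in $\V(U_1)$ for a slightly smaller interval $U_1$. For suitable choices it is still not a polynomial of degree less than $e$, so its $e$-th derivative is nonzero somewhere. Translate that point to the origin, subtract a Taylor polynomial and multiply by a constant. We obtain a function $u(x)=x^e+o(x^e)$ which belongs to $\V$ near the origin. Pulling back by $\tau^m$ shows that $\kappa^{-me}u(\kappa^mx)$ belongs to $\V$ on intervals which exhaust $\R$. These functions converge to $x^e$, proving the claim.

\smallskip
\emph{Step 3: every $g\in G$ is affine on the interval $U=\Omega\cap g^{-1}(\Omega)$.}
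Suppose that $g$ is not. Then $1/Dg\in\V(U)$ is not constant, so $x\in\V(\R)$ by the claim, and hence $g/Dg\in\V(U)$. The functions $1/Dg$ and $g/Dg$ cannot both be affine. Otherwise $g$ would be a non-affine M\"obius map, for which $1/Dg$ has degree $2$. So $x^2\in\V(\R)$ as well. It follows that all increasing affine maps are approximable on $\R$, and that all M\"obius maps sufficiently near the identity are approximable on $[-2,2]$.

We next find markings close to the trivial tuple. Fix $\eta>0$. Choose affine maps $a_1,a_2$, within $\eta$ of the identity on $[-2,2]$, which generate a dense subgroup of the group of increasing affine maps. Any two with different fixed points and multiplicatively independent slopes generate such a subgroup. Choose $x_0$ so near $-\infty$ that $s_i(x_0)\in\Omega$ for all $i$. For small $\rho>0$, each of the maps
$$x\longmapsto\frac{s_i(x_0+\rho x)-s_i(x_0)}{\rho\,Ds_i(x_0)}$$
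is within $\eta$ of the identity on $[-2,2]$. This map is $s_i$ composed on both sides with affine maps. Approximate those by words $u_i(a_1,a_2)$ and $v_i(a_1,a_2)$, and then approximate $a_1,a_2$ on a sufficiently large compact set by $g_1,g_2\in G$. We obtain a marking
$$\big(g_1,\ g_2,\ \big(u_i(g_1,g_2)\,s_i\,v_i(g_1,g_2)\big)_{i\leq k},\ 1,\dots,1\big)$$
of length $n$ whose members are all within $2\eta$ of the identity on $[-2,2]$.

Let $\eta\to0$ in the identity $W=1$. For all M\"obius maps $f_1,f_2$ sufficiently near the identity, we find that $W_0(f_1,f_2)$ is the identity on $[-1,1]$. By analyticity, $W_0$ is then a law of $\mathrm{PSL}_2(\R)$. This is impossible, since that group contains $\FF_2$.

\smallskip
\emph{Step 4: conclusion.}
By Step 3, taking germs at $-\infty$ maps $G$ to the affine group, which is metabelian. So each $g\in G^{(2)}$ is the identity near $-\infty$. It is then the identity on $\Omega\cap g^{-1}(\Omega)$, which forces this interval to be all of $\Omega$. Since $G$ has no interior fixed point, the images of $\Omega$ under $G$ cover $(0,1)$. The normal subgroup $G^{(2)}$ is trivial on each of them.
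\end{proof}

In the discrete case, enough of $G$ can be conjugated into $G_p$ to control the whole group.

\begin{proposition}\label{prop:solvable}
Suppose that for every element adapted to either endpoint, the corresponding group $P$ of Proposition \ref{prop:law} is solvable of derived length at most $d$. Then $G^{(2d+3)}$ acts trivially on $[0,1]$.
\end{proposition}

\begin{proof}
If there is an adapted element of the first kind, then $P$ is the image of $G'$ and we are done. So by Lemma \ref{lemma:adapted} and Proposition \ref{prop:flows}, we may assume that each endpoint has an adapted element of the second kind, and that $G$ is discrete at both of the corresponding fixed points.

Let $\tau$ and $p$ belong to the endpoint $0$, and choose $h\in G$ with $h(p)<p$. For $g\in G'$, Lemma \ref{lemma:zoom}(2) shows that $h^{-1}\tau^jg\tau^{-j}h$ tends to the identity in the $C^1$ topology near $p$. It therefore fixes $p$ for large $j$. Thus every finitely generated subgroup of $G'$ is conjugate into $G_p$. As $(G_p)^{(d+1)}$ is trivial on $[0,p]$, every element of $G^{(d+2)}$ is the identity near $0$. By symmetry, every such element is also the identity near $1$.

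A finitely generated subgroup of $G^{(d+2)}$ is consequently supported in some interval $[0,b]$ with $b<1$. Some element of $G$ carries $b$ into $(0,p)$. So the subgroup is conjugate to a subgroup of $G_p$ supported in $[0,p]$, and its action has derived length at most $d+1$. Hence $G^{(2d+3)}$ acts trivially.
\end{proof}

We now drop the standing assumptions and use Proposition \ref{prop:solvable} twice, first for laws and then for girth.

\begin{theorem}\label{thm:law}
A group of orientation-preserving $C^2$ diffeomorphisms of a compact interval which satisfies a law of length at most $\ell$ is solvable, of derived length at most $2^{\ell+1}-3$.
\end{theorem}

\begin{proof}
We use induction on $\ell$. For $\ell=1$ the group is trivial. For $\ell>1$, it suffices to bound the derived length of the action of each finitely generated subgroup $G$ on the closure of each of its orbitals. Since $G$ has a law, such an action satisfies the standing assumptions, after rescaling the interval. By Proposition \ref{prop:law}(2), each group $P$ satisfies a law of length less than $\ell$. It consists of $C^2$ diffeomorphisms of a compact interval, so its derived length is at most $d=2^\ell-3$. Proposition \ref{prop:solvable} gives the bound $2d+3=2^{\ell+1}-3$.
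\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a $k$-generator group of orientation-preserving $C^2$ diffeomorphisms of $[0,1]$. Exactly one of the following holds:
\begin{enumerate}
\item $G$ is solvable;
\item $G$ converges to $\FF_m$ in $\mathcal G_m$ for every $m\geq k+4$.
\end{enumerate}
\end{theorem}

\begin{proof}
A solvable group satisfies a law, so (1) excludes (2). Suppose that $G$ does not converge to $\FF_m$ for some $m\geq k+4$. By Lemma \ref{lemma:alternating}, it satisfies an alternating word $W$ with $m-2\geq k+2$ constants. Consider the action of $G$ on the closure of any orbital. By Proposition \ref{prop:law}(1), the groups $P$ satisfy the law $W_0$. By Theorem \ref{thm:law}, their derived length is at most a number $d$ depending only on $W_0$. Proposition \ref{prop:solvable} shows that $G^{(2d+3)}$ is trivial on every orbital, so $G$ is solvable.
\end{proof}

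Since $F$ embeds in the group of $C^\infty$ diffeomorphisms \cite{GS}, we obtain in particular the following.

\begin{corollary}
Every non-solvable $k$-generator subgroup of Thompson's group $F$ converges to $\FF_m$ for all $m\geq k+4$.
\end{corollary}

On the circle the same alternative holds, except that we pass to a subgroup of finite index when there is a finite orbit.

\begin{corollary}\label{cor:circle}
Let $G$ be a $k$-generator group of orientation-preserving $C^2$ diffeomorphisms of the circle.
\begin{enumerate}
\item If $G$ has a finite orbit, then either $G$ is solvable or a subgroup of finite index converges to a nonabelian free group.
\item If $G$ has no finite orbit, then either $G$ is abelian or $G$ converges to $\FF_m$ for all $m\geq k+3$.
\end{enumerate}
Moreover, every group of orientation-preserving $C^2$ diffeomorphisms of the circle which satisfies a law is solvable.
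\end{corollary}

\begin{proof}
In case (1), the pointwise stabilizer of the finite orbit is normal with finite cyclic quotient. Cut the circle at a point of the orbit and apply Theorem \ref{thm:main} to this subgroup.

In case (2), suppose that $G$ does not converge to $\FF_m$, where $m\geq k+3$. Let $\widetilde G$ be the group of all lifts of elements of $G$ to $\R$; it has $k+1$ generators. A word $v$ which vanishes on the projection of a marking of $\widetilde G$ takes a central value on that marking. Its commutator with a suitable variable is then a nontrivial relation. So $\widetilde G$ does not converge to $\FF_m$ either, and it satisfies an alternating word.

Apply Corollary \ref{cor:dominant} at one end of $\R$. The subgroup $H$ consists of the lifts which have a fixed point, and $\Fix(H)\neq\emptyset$ by compactness of the circle. The order on $\widetilde G/H$ is Archimedean, since every lift has bounded displacement and a lift without fixed points has displacement bounded away from zero. By H\"older's theorem, $\widetilde G/H$ is abelian. Thus $G'$ fixes pointwise the image $X$ of $\Fix(H)$ in the circle, which is closed and $G$-invariant. If every generator of $G$ had a periodic point, then $H\langle T_1\rangle$ would have finite index in $\widetilde G$, and the points of $X$ would have finite orbits. So some generator has no periodic point. By Denjoy's theorem its orbits are dense. Hence $X$ is the whole circle and $G$ is abelian.

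Finally, suppose that a group has a law of length $\ell$. By (2), each finitely generated subgroup is abelian or has a finite orbit. By Theorem \ref{thm:law}, all these subgroups have derived length at most $2^{\ell+1}-2$, and so does the group.
\end{proof}

\section{A group of $C^1$ diffeomorphisms without free limits}\label{sec:C1}

The example in this section combines several known constructions. We begin with finite solvable groups which share a law but have unbounded derived length, in the spirit of de Cornulier and Mann \cite{CM}. We replace them by orderable groups, using an observation of Farkas \cite{Fa}. These are then made to act on disjoint intervals, as Farb and Franks \cite{FF} do for nilpotent groups.

\begin{lemma}\label{lemma:groups}
For each $j\geq1$ there is a $2$-generator, virtually abelian, left-orderable group $\Gamma_j$ which satisfies the law $\big[[x_1,x_2]^5,[x_3,x_4]^5\big]$ and has a finite solvable quotient of derived length at least $j$.
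\end{lemma}

\begin{proof}
There are finite groups of exponent $5$ with arbitrarily large derived length \cite{BMW}. Let $E=\langle e_1,\dots,e_r\rangle$ be one of derived length at least $j$. Let $Q$ be the subgroup of $E\wr(\Z/r\Z)$ generated by the cyclic shift and the element $(e_1,\dots,e_r)\in E^r$. It is finite and solvable, and satisfies the law $[x_1,x_2]^5$. Its intersection with $E^r$ projects onto $E$, so its derived length is at least $j$.

Write $Q=\FF_2/R$ and put $\Gamma_j=\FF_2/R'$. The subgroup $R/R'$ is free abelian of finite index, and the stated law holds.

By the Burns--Hale theorem \cite{BH}, a group is left-orderable if each of its nontrivial finitely generated subgroups maps onto $\Z$. Let $A$ be such a subgroup of $\Gamma_j$. If $A\leq R/R'$, there is nothing to prove. Otherwise let $B\leq\FF_2$ be the preimage of the image $\bar A$ of $A$ in $Q$. The image of $A$ in the free abelian group $B/B'$ maps onto $\bar A/\bar A'$, which is nontrivial because $Q$ is solvable. So $A$ maps onto $\Z$.
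\end{proof}

The next lemma is standard. We include the proof, which uses a family of diffeomorphisms due to Yoccoz; see \cite{FF,N2}.

\begin{lemma}\label{lemma:realize}
Let $\Gamma$ be a virtually abelian, left-orderable group with a finite generating set $S$. Let $I$ be a compact interval and $\epsilon>0$. Then $\Gamma$ acts faithfully on $I$ by $C^1$ diffeomorphisms with derivative $1$ at the endpoints, in such a way that $|Ds-1|\leq\epsilon$ for all $s\in S$.
\end{lemma}

\begin{proof}
For $l>0$ define $\psi_l\colon\R\to(0,l)$ by $\psi_l(u)=\frac l2+\frac l\pi\arctan(lu)$. The derivative of $\psi_{l'}\psi_l^{-1}$ at $\psi_l(u)$ is
$$\frac{l'^2(1+l^2u^2)}{l^2(1+l'^2u^2)}.$$
It lies between $1$ and $(l'/l)^2$, and tends to $1$ at both endpoints.

Put $l_\gamma=c\,(M+|\gamma|)^{-d}$, where $|\gamma|$ is the word length and $M\geq1$. As $\Gamma$ has polynomial growth, we can fix $d$ so that these numbers are summable, and then choose $c$ so that their sum is the length of $I$. For $s\in S$, the ratio $(l_{s\gamma}/l_\gamma)^2$ tends to $1$ as $|\gamma|\to\infty$. If $M$ is large, it is within $\epsilon$ of $1$ for every $\gamma$.

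Arrange disjoint open intervals $I_\gamma$ of length $l_\gamma$ in $I$ according to a left order on $\Gamma$. Let $g\in\Gamma$ map $I_\gamma$ to $I_{g\gamma}$ by $\psi_{l_{g\gamma}}\psi_{l_\gamma}^{-1}$, suitably translated. This is an order-preserving action on a set of full measure, and it extends to a faithful action on $I$ by homeomorphisms. For $s\in S$, extend the derivative of $s$ from $\bigcup I_\gamma$ to $I$ by the value $1$. The estimates above show that the resulting function is continuous and within $\epsilon$ of $1$. Summing the lengths of the image intervals shows that $s$ is a primitive of this function.
\end{proof}

\begin{theorem}\label{thm:C1}
There is a $2$-generator group of orientation-preserving $C^1$ diffeomorphisms of $[0,1]$ which satisfies a law and is not virtually solvable. In particular, the girth of all its markings is bounded.
\end{theorem}

\begin{proof}
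Let $\Gamma_j=\langle a_j,b_j\rangle$ act on $[\frac1{j+1},\frac1j]$ as in Lemma \ref{lemma:realize}, with $\epsilon=1/j$. Define $a$ and $b$ to agree with $a_j$ and $b_j$ on these intervals and to fix $0$. They are $C^1$ diffeomorphisms of $[0,1]$. The group $\Gamma=\langle a,b\rangle$ embeds in $\prod_j\Gamma_j$, so it satisfies the law of Lemma \ref{lemma:groups}. It also maps onto every $\Gamma_j$.

If $\Gamma$ had a solvable normal subgroup of index $i$ and derived length $d$, every finite solvable quotient of $\Gamma$ would have derived length at most $d+i$. This contradicts Lemma \ref{lemma:groups}. Finally, every marking of $\Gamma$ has length at least two, so a law in two variables bounds its girth.
\end{proof}

\begin{thebibliography}{BMW}

\bibitem[Ak1]{Ak1} A. Akhmedov, \emph{The girth of groups satisfying Tits alternative}, J. Algebra 287 (2005), 275--282.

\bibitem[Ak2]{Ak2} A. Akhmedov, \emph{Girth Alternative for subgroups of $PL_o(I)$}, arXiv:1105.4908.

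\bibitem[AST]{AST} A. Akhmedov, M. Stein and J. Taback, \emph{Free limits of Thompson's group $F$}, arXiv:0908.1268.

\bibitem[BMW]{BMW} S. Bachmuth, H. Y. Mochizuki and D. Walkup, \emph{A nonsolvable group of exponent $5$}, Bull. Amer. Math. Soc. 76 (1970), 638--640.

\bibitem[BE]{BE} L. Bartholdi and A. Erschler, \emph{Ordering the space of finitely generated groups}, Ann. Inst. Fourier 65 (2015), 2091--2144.

\bibitem[B]{B} M. G. Brin, \emph{The free group of rank $2$ is a limit of Thompson's group $F$}, arXiv:0904.2626.

\bibitem[BS]{BS} M. G. Brin and C. C. Squier, \emph{Groups of piecewise linear homeomorphisms of the real line}, Invent. Math. 79 (1985), 485--498.

\bibitem[BH]{BH} R. G. Burns and V. W. D. Hale, \emph{A note on group rings of certain torsion-free groups}, Canad. Math. Bull. 15 (1972), 441--445.

\bibitem[CG]{CG} C. Champetier and V. Guirardel, \emph{Limit groups as limits of free groups}, Israel J. Math. 146 (2005), 1--75.

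\bibitem[CM]{CM} Y. de Cornulier and A. Mann, \emph{Some questions on group laws}, in Geometric Group Theory, Trends in Mathematics, Birkh\"auser, 2007.

\bibitem[FF]{FF} B. Farb and J. Franks, \emph{Groups of homeomorphisms of one-manifolds III: nilpotent subgroups}, Ergodic Theory Dynam. Systems 23 (2003), 1467--1484.

\bibitem[Fa]{Fa} D. R. Farkas, \emph{Miscellany on Bieberbach group algebras}, Pacific J. Math. 59 (1975), 427--435.

\bibitem[GS]{GS} \'E. Ghys and V. Sergiescu, \emph{Sur un groupe remarquable de diff\'eomorphismes du cercle}, Comment. Math. Helv. 62 (1987), 185--239.

\bibitem[Nk]{Nk} I. Nakai, \emph{Separatrices for non solvable dynamics on $\mathbb C,0$}, Ann. Inst. Fourier 44 (1994), 569--599.

\bibitem[N1]{N1} A. Navas, \emph{Groupes r\'esolubles de diff\'eomorphismes de l'intervalle, du cercle et de la droite}, Bull. Braz. Math. Soc. 35 (2004), 13--50.

\bibitem[N2]{N2} A. Navas, \emph{Groups of circle diffeomorphisms}, University of Chicago Press, 2011.

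\bibitem[N3]{N3} A. Navas, \emph{Groups, orders, and laws}, Groups Geom. Dyn. 8 (2014), 863--882.

\bibitem[OS]{OS} A. Yu. Olshanskii and M. V. Sapir, \emph{On $k$-free-like groups}, arXiv:0811.1607.

\bibitem[R]{R} J. C. Rebelo, \emph{Ergodicity and rigidity for certain subgroups of $\mathrm{Diff}^\omega(S^1)$}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999), 433--453.

\end{thebibliography}

\end{document}
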